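Claude

*Autonomous unpublished manuscript*

# FIBRATIONS of SPHERES by GREAT 3-SPHERES which are NOT TOPOLOGICALLY HOPF

We construct real-analytic fibrations of the round spheres $S^{23}, S^{39}, S^{71},\dots$ by great 3-spheres which no homeomorphism carries to a Hopf fibration. This disproves the conjecture, going back to Gluck, Warner and Yang, that every smooth fibration of a sphere by great subspheres is topologically equivalent to a Hopf fibration. The examples are obtained by rotating the Hopf fibres inside the orbits of $Sp(2)$, and are recognized by real K-theory.

**MAIN THEOREM.** *Let $n=2^a+1$ with $a\ge 2$. Then the unit sphere $S^{4n+3}$ has a real-analytic fibration $F$ by great 3-spheres, with base space diffeomorphic to $\mathbb HP^n$, such that:*

*(i) The fibres of $F$ are not the orbits of any free continuous action of the group $S^3$. In particular, no homeomorphism of $S^{4n+3}$ takes $F$ to a Hopf fibration.*

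*(ii) No path of great 3-sphere fibrations joins $F$ to a Hopf fibration, even if the fibrations along the path are only required to be continuous.*

Every great circle fibration of $S^3$ can be deformed to a Hopf fibration [Gluck - Warner, 1983], and this is what makes the orthogonal contact structure tight in [Gluck, 2018]. Every smooth fibration of $S^7$ by great 3-spheres, or of $S^{15}$ by great 7-spheres, is topologically equivalent to a Hopf fibration [Gluck - Warner - Yang, 1983]. The conjecture that this holds for all smooth great sphere fibrations is stated, with its history, in [Cahn - Gluck - Nuchi, 2015].

[Harrison, 2022, Question 1.1] lists the three main questions of the subject: equivalence to a Hopf fibration, deformation to one, and deformation retraction of the space of all fibrations to the Hopf fibrations. The Main Theorem answers all three in the negative, in the continuous category as well as the smooth one. No exotic smooth structure is involved, since the total space, the fibre and the base are all standard.

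As reported in [McKay, 2013], it is asserted in [Sato, 1986] that the structure group of every great 3-sphere fibration reduces to $Sp(1)$. Part (i) shows that this assertion is false. It does not contradict the conclusion drawn there about the homotopy type of the base.

The conjecture arose as an approach to the topology of Blaschke manifolds. A proof of the Blaschke conjecture itself has been announced in [OpenAI, 2026]; we make no use of it.

## An overview of the proofs.

Let $S=S^{4n+3}$ be the unit sphere in the space of $m\times 2$ quaternionic matrices, where $n=2m-1$. The group $G=Sp(2)$ acts isometrically on $S$ by right multiplication. Its subgroup $K\cong S^3$ of scalar matrices gives the Hopf fibration
$$p:S\to S/K=\mathbb HP^n .$$

The orbits of any conjugate $gKg^{-1}$ are also great 3-spheres, and they stay inside the orbits of $G$. So we may use different conjugates on different $G$-orbits without any two fibres colliding. Such a choice is recorded by a map $\varphi:S\to G/K$ which is constant on the orbits of $G$. This map descends to $\mathbb HP^n$, and we let $\Lambda_\varphi$ be the principal $K$-bundle over $\mathbb HP^n$ which it pulls back from $G\to G/K$.

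**Proposition 1.** *Let $\varphi:S\to G/K$ be smooth and constant on the orbits of $G$. Then the formula*
$$p_\varphi(x)=xgK,\qquad\text{where }\ \varphi(x)=gK,$$
*defines a smooth fibration $F_\varphi$ of $S$ by great 3-spheres, with base $\mathbb HP^n$. It is real-analytic if $\varphi$ is. Its transition functions are $q\mapsto k_1qk_2^{-1}$, where $k_1$ and $k_2$ are transition functions for the Hopf bundle and for $\Lambda_\varphi$.*

**Proposition 2.** *If $\Lambda_\varphi$ is nontrivial, then $F_\varphi$ has properties (i) and (ii) of the Main Theorem.*

To make $\Lambda_\varphi$ nontrivial, we need an essential map out of $\mathbb HP^n$ which is constant along the $G$-orbits. Let $\kappa:\mathbb HP^n\to S^{4n}$ be the collapse onto the top cell, and let $\sigma$ generate the stable 7-stem.

**Proposition 3.** *If $m\ge3$ is odd, there is a map $c:\mathbb HP^n\to S^{4n-7}$ such that $c\circ p$ is constant on the orbits of $G$, and $3c\simeq s\circ\kappa$ for some odd multiple $s$ of $\sigma$.*

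We follow $c$ by a map $S^{4n-7}\to G/K$ made from one of Adams' elements of order two. If the resulting bundle $\Lambda_\varphi$ were trivial, we would get a map $\mathbb HP^{n-1}\to S^3$ which is nonzero in real K-theory. The last proposition rules this out.

**Proposition 4.** *If $N=2^a$ with $a\ge 2$, then every continuous map $\mathbb HP^N\to S^3$ induces zero in reduced real K-theory.*

A nontrivial $S^3$-bundle such as our $\Lambda_\varphi$ amounts to an essential self-map of $\mathbb HP^n$ of degree zero. Such maps were found for $n=3,4,5$ in [Marcum - Randall, 1976]; see also [Gonçalves - Spreafico, 2006]. Our proof of Proposition 4 borrows two ideas. One is the relation between the periodic homotopy of $S^3$ and that of $\mathbb RP^2$, from [Mahowald, 1982]. The other is the use of the equivariant diagonal to obstruct desuspension, as in [Crabb, 1980].

## Tools for the proofs.

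### (1) Homeomorphisms of the 3-sphere.

The inclusion $O(4)\to \mathrm{Homeo}(S^3)$ is a weak homotopy equivalence [Hatcher, 1983; Cerf, 1968]. Hence two Euclidean 4-plane bundles over a finite complex are isomorphic if their unit sphere bundles are isomorphic as topological fibre bundles.

### (2) Stable maps and Steenrod squares.

If $Z$ is a complex of dimension at most $2r-2$, then $[Z,S^r]$ is the abelian group of stable maps.

The stable stems $\pi_3^s=\mathbb Z/24$ and $\pi_7^s=\mathbb Z/240$ are generated by the Hopf maps $\nu$ and $\sigma$, and $\sigma\nu=0$. An element of $\pi_3^s$ is an odd multiple of $\nu$ exactly when $Sq^4$ is nonzero in its mapping cone. The same holds for $\pi_7^s$, $\sigma$ and $Sq^8$. See [Toda, 1962].

If $u$ generates $H^4(\mathbb HP^n;\mathbb Z/2)$, then $Sq^4u^i=i\,u^{i+1}$ and $Sq^8u^i=\binom i2u^{i+2}$.

### (3) The cohomology theory $J$.

All generalized cohomology groups will be reduced. Let $KO$ be real K-theory completed at 2, let $\psi$ be the stable Adams operation $\psi^3$, and let $J$ be the fibre of $\psi-1:KO\to KO$. For any spectrum $Z$ we get a natural exact sequence
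$$0\to \operatorname{coker}\big(\psi-1\text{ on }KO^{i-1}(Z)\big)\xrightarrow{\ \partial\ }J^i(Z)\xrightarrow{\ d\ }\ker\big(\psi-1\text{ on }KO^{i}(Z)\big)\to0 .$$

The spectrum $J$ is the $K(1)$-localization of the sphere spectrum at the prime 2, and the image of $\sigma$ generates $\pi_7J=\partial(\pi_8KO)=\mathbb Z/16$. See [Adams, 1966; Bousfield, 1979; Ravenel, 1984].

A map $f:Z\to S^3$ gives a class $[f]\in J^3(Z)$, and $d[f]$ is the pull-back of the generator of $KO^3(S^3)$.

### (4) The real K-theory of $\mathbb HP^N$.

Let $z=L-2$, where $L$ is the Hopf bundle viewed as a complex 2-plane bundle. Then $z,\dots,z^N$ is a basis for the complex K-theory of $\mathbb HP^N$, with $z^{N+1}=0$ and $\psi^3z=z(z+3)^2$.

The $KO^*$-module $KO^*(\mathbb HP^N)$ is free on the first $N$ powers of the Euler class of the Hopf bundle. This class has degree 4 and complexifies to $\pm z$. From the coefficients of $KO$ we read off the following.

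**(4a)** $KO^5(\mathbb HP^N)=0$. Complexification identifies $KO^4(\mathbb HP^N)$ with the 2-adic lattice having the basis $z^i$ ($i$ odd) and $2z^i$ ($i$ even), $1\le i\le N$. On this lattice, $\psi$ acts by $z^i\mapsto \tfrac19z^i(z+3)^{2i}$.

**(4b)** $KO^3(\mathbb HP^N)$ and $KO^2(\mathbb HP^N)$ are $\mathbb F_2$-vector spaces with bases $\eta z^i$ and $\eta^2z^i$ respectively, $i$ odd. Here $\eta$ generates $\pi_1KO$, and it kills the classes $2z^i$.

For odd $i$ the number $\binom{2i}{2}$ is odd. So $\psi-1$ takes $\eta z^i$ to $\eta z^{i+2}$ plus higher terms, and likewise for $\eta^2z^i$. This has two consequences.

**(4c)** If $N$ is even, the only nonzero $\psi$-invariant class in $KO^3(\mathbb HP^N)$ is $\eta z^{N-1}$.

**(4d)** For every $N\geq 1$, the kernel of $d$ in $J^3(\mathbb HP^N)$ is $\mathbb Z/2$, generated by $\partial(\eta^2z)$. Hence a class in this kernel extends over $\mathbb HP^{N+1}$, and is zero if its restriction to $\mathbb HP^1$ is zero.

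### (5) Adams' elements on the 3-sphere.

**(5a)** For each $j\ge1$ there is an element $\mu\in\pi_{8j+4}(S^3)$ with $2\mu=0$ and $d[\mu]\ne0$.

This is known from [Adams, 1966; Curtis, 1969], and we recall the reason. For $j=1$, take Toda's element $\mu_3$ in $\pi_{12}(S^3)=\mathbb Z/2\oplus\mathbb Z/2$. For larger $j$, extend $\mu_3$ over $Y=S^{12}\cup_2e^{13}$, precompose with an iterate of Adams' map $\Sigma^8Y\to Y$, and restrict to the bottom cell. The result is killed by 2. Adams' map is an isomorphism on $KO^3(Y)=\mathbb Z/4$, and the generators of this group are exactly the classes which are nonzero on the bottom cell. So $d[\mu]\neq 0$.

**(5b)** If $s\in\pi_{8j+11}(S^{8j+4})$ is an odd multiple of $\sigma$, then $[\mu\circ s]\ne0$ in $J^3(S^{8j+11})$.

Indeed, the image of $s$ in $\pi_7J$ is $\partial b$ for a generator $b$ of $\pi_8KO$. Therefore $[\mu\circ s]=\partial(d[\mu]\cdot b)$. The product $d[\mu]\cdot b$ is the nonzero element of $\pi_{8j+9}KO=\mathbb Z/2$. On this group $\psi-1$ vanishes, so $\partial$ is injective there.

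## Set up for the proofs.

Let $V\cong\mathbb R^{8m}$ be the space of $m\times2$ quaternionic matrices, with $|x|^2=\sum|x_{ij}|^2$. Let
$$G=\{g\in M_2(\mathbb H):gg^*=I\},\qquad K=\{qI:|q|=1\}.$$
Points of quaternionic projective spaces are right quaternionic lines.

A **continuous great 3-sphere fibration** of $S$ is a partition of $S$ into great 3-spheres for which the map $S\to G_4V$, sending each point to the 4-plane spanned by its fibre, is continuous. A **path** of such fibrations is a family $F_t$ for which the corresponding map $S\times[0,1]\to G_4V$ is continuous. The **Hopf fibrations** are the images of the fibration $p$ under isometries of $S$.

## Proof of Proposition 1.

Fix $y\in S$ and write $\varphi(y)=gK$. If $p_\varphi(x)=yK$, then $x$ lies in the $G$-orbit of $y$. So $\varphi(x)=gK$ as well, and $x\in yKg^{-1}$. Conversely, each $x\in yKg^{-1}$ has $\varphi(x)=gK$ and $p_\varphi(x)=yK$. Thus
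$$p_\varphi^{-1}(yK)=yKg^{-1}.$$
This is the image of a Hopf fibre under a linear isometry, and so is a great 3-sphere.

Over a small open set $U\subset\mathbb HP^n$, choose smooth maps $y:U\to S$ and $g:U\to G$ with $p(y(b))=b$ and $\varphi(y(b))=g(b)K$. These are local sections of the Hopf bundle and of $\Lambda_\varphi$. The map
$$U\times K\to p_\varphi^{-1}(U),\qquad (b,q)\mapsto y(b)\,q\,g(b)^{-1}$$
is a smooth bijection. Its inverse is smooth too, since we recover $b$ as $p_\varphi(x)$, and then recover $q$ from the equation $x\,g(b)=y(b)\,q$. So this is a local trivialization.

Replacing $y$ by $yk_1$ and $g$ by $gk_2$ changes the fibre coordinate by $q\mapsto k_1qk_2^{-1}$. If $\varphi$ is real-analytic, all these maps can be chosen real-analytic. $\square$

## Proof of Proposition 2.

Let $E$ be the 4-plane bundle over $\mathbb HP^n$ spanned by the fibres of $F_\varphi$. Call a 4-plane bundle **one-sided** if it admits transition functions of the form $q\mapsto kq$, with $k$ a unit quaternion.

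**If $E$ is one-sided, then $\Lambda_\varphi$ is trivial.** The second exterior power of an oriented Euclidean 4-plane bundle splits into its self-dual and anti-self-dual halves. As an unordered pair, these do not depend on the orientation. For transition functions $q\mapsto k_1qk_2^{-1}$, the two halves have transition functions $\mathrm{Ad}\,k_1$ and $\mathrm{Ad}\,k_2$. In particular, one half of a one-sided bundle is trivial.

By Proposition 1, the two halves for $E$ are the adjoint bundles of the Hopf bundle and of $\Lambda_\varphi$. The first has nonzero Pontryagin class. So if $E$ is one-sided, the second is trivial, and the structure group of $\Lambda_\varphi$ reduces to $\{\pm1\}$. Since $\mathbb HP^n$ is simply connected, $\Lambda_\varphi$ is then trivial.

**If (i) fails, then $E$ is one-sided.** The orbit map of a free continuous action of $S^3$ on $S$ is a principal bundle [Gleason, 1950], and so is the sphere bundle of a one-sided 4-plane bundle. If the orbits are the fibres of $F_\varphi$, this 4-plane bundle is isomorphic to $E$ by Tool (1). Note also that a homeomorphism taking $F_\varphi$ to a Hopf fibration would produce such an action.

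**If (ii) fails, then $E$ is one-sided.** Let $F_t$ be a path from a Hopf fibration $F_0$ to $F_1=F_\varphi$. Let $B\subset G_4V\times[0,1]$ consist of the pairs $(P,t)$ such that $P$ is spanned by a fibre of $F_t$, and let $B_t$ be its slice at time $t$.

The evident map from $S\times[0,1]$ to the tautological sphere bundle over $B$ is a continuous bijection of compact Hausdorff spaces, hence a homeomorphism. Comparing the exact homotopy sequences of $S\times\{0\}\to B_0$ and $S\times[0,1]\to B$, we see that $B_0\subset B$ is a weak homotopy equivalence.

Since $B_1\cong\mathbb HP^n$ is a finite complex, its inclusion in $B$ is homotopic to a map into $B_0$. So $E$ is pulled back from the 4-plane bundle of $F_0$, which is one-sided. $\square$

## Proof of Proposition 3.

Put $k=m-2$ and $r=4n-7=8m-11$. Since $m\ge3$ is odd, $k$ is odd, $n\equiv1 \pmod 4$ and $r\ge13$.

**Coordinates.** Let $x_1,\dots,x_m\in\mathbb H^2$ be the rows of $x\in S$. Where $x_1\ne0$, put $e=x_1/|x_1|\in S^7$ and write
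$$x_i/|x_1|=t_i\,e+v_i,\qquad t_i\in\mathbb H,\quad v_i\in e^\perp=\{v\in\mathbb H^2:ve^*=0\},$$
for $i=2,\dots,m$. In these coordinates $g\in G$ acts by $(e,t,v)\mapsto(eg,t,vg)$.

Each $e^\perp$ is a *left* quaternionic line. Dividing by the right action of $K$, we get two left quaternionic line bundles over $S^7/K=\mathbb HP^1$, namely
$$\xi=\{(e,v):v\in e^\perp\}/K\qquad\text{and}\qquad \zeta=(S^7\times\mathbb H)/K .$$

The decomposition of a row as $te+v$ shows that $\zeta\oplus\zeta$ is the sum of $\xi$ and a trivial bundle. Hence $w_4(\xi)=0$. On the other hand $\zeta$ is the Hopf line bundle, with $w_4(\zeta)\neq0$. So $\xi$ is the pull-back of $\zeta$ by a map $\theta:\mathbb HP^1\to\mathbb HP^1$ of **even degree**.

The locus $x_1=0$ is a copy of $\mathbb HP^{n-2}$ in $\mathbb HP^n$, and our coordinates give
$$T:=\mathbb HP^n/\mathbb HP^{n-2}=S^{4m-4}\wedge \mathrm{Th}(\xi^{\oplus(k+1)}).$$
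Here the sphere carries the coordinates $t$, and the Thom space carries $e$ and $v$. This space has the form $T=S^{r+3}\cup e^{r+7}$.

**The map $c$.** Let $\omega$ be any left quaternionic line bundle over $\mathbb HP^1$, with a metric. A nonzero vector $v$ of $\omega^{\oplus(k+1)}$ can be written as $(a_0w,\dots,a_kw)$, with $w$ a unit vector of $\omega$. Replacing $w$ by $qw$ replaces each $a_i$ by $a_iq^{-1}$, so the point $[a]\in\mathbb HP^k$ is well defined. We get a map
$$\delta_\omega:\mathrm{Th}(\omega^{\oplus(k+1)})\to S^1\wedge(\mathbb HP^k/\mathbb HP^{k-1})=S^{4k+1},\qquad v\mapsto |v|\wedge[a],$$
where $S^1$ is $[0,\infty]$ with its ends identified to the base point.

Define
$$\bar c=\mathrm{id}\wedge\delta_\xi:T\to S^{4m-4}\wedge S^{4k+1}=S^r,$$
and let $c$ be the composite of $\bar c$ with the collapse $\mathbb HP^n\to T$. The quantities $t$, $|v|$ and $[a]$ are unchanged by the action of $G$, as is the condition $x_1=0$. So $c\circ p$ is constant on the orbits of $G$.

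**Two Hopf invariants.** The mapping cone of a map $T\to S^r$ has cells in dimensions $r$, $r+4$ and $r+8$. Applying $Sq^4$ and $Sq^8$ to its bottom class gives the usual homomorphisms
$$H_4,\,H_8:[T,S^r]\to\mathbb Z/2 .$$

We first compute these for $\bar c$. The map $(e,a)\mapsto[a:e]$ identifies $\mathrm{Th}(\zeta^{\oplus(k+1)})$ with $\mathbb HP^{k+2}/\mathbb HP^k$. The coordinates $|a|$ and $[a]$ describe a mapping cylinder neighborhood of $\mathbb HP^k$ in $\mathbb HP^{k+2}$. Therefore $\delta_\zeta$ is, up to sign, the connecting map of the cofibration
$$S^{4k}\to\mathbb HP^{k+2}/\mathbb HP^{k-1}\to\mathbb HP^{k+2}/\mathbb HP^k .$$
Its mapping cone is the suspension of the middle space. There $Sq^4$ is nonzero on the bottom class, because $k$ is odd.

Now $\delta_\xi$ is the composite of $\delta_\zeta$ with the map of Thom spaces induced by $\theta$. That map has degree $\pm1$ on the bottom cell and even degree on the top cell. By naturality,
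$$H_4(\bar c)=1,\qquad H_8(\bar c)=0 .$$

Next let $\delta:T\to S^r$ be the connecting map of the cofibration
$$S^{4n-8}\to\mathbb HP^n/\mathbb HP^{n-3}\to T .$$
Its composite with the collapse $\mathbb HP^n\to T$ is null-homotopic. Since $n-2\equiv3\pmod4$, both $n-2$ and $\binom{n-2}2$ are odd, so
$$H_4(\delta)=1,\qquad H_8(\delta)=1 .$$

**Conclusion.** Both $\bar c$ and $\delta$ restrict to odd multiples of $\nu$ on the bottom cell of $T$. Since $\pi_3^s=\mathbb Z/24$, there is an odd integer $\ell$ such that $3\bar c-\ell\delta$ is null-homotopic on that cell.

Hence $3\bar c-\ell\delta$ factors through the top cell of $T$, by a map $s:S^{4n}\to S^r$. Since $H_8(3\bar c-\ell\delta)=1$, this map $s$ is an odd multiple of $\sigma$. Pulling back to $\mathbb HP^n$ kills $\delta$ and leaves $3c\simeq s\circ\kappa$. $\square$

## Proof of Proposition 4.

Suppose that $f:\mathbb HP^N\to S^3$ has $d[f]\ne0$. By (4c),
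$$d[f]=\eta z^{N-1}.$$
We will use the fact that $f$ is a map of spaces, and not merely a stable map, to refine this class to a $\psi$-invariant class in $KO^4(\mathbb HP^N)/2$. Then we will check that no such refinement exists.

### Step 1. The class $[f]$ comes from the top two cells.

Let $A=\mathbb HP^N/\mathbb HP^{N-2}=S^{4N-4}\cup e^{4N}$, with collapsing map $\pi:\mathbb HP^N\to A$. The generator of $KO^3(A)=\mathbb Z/2$ is $\psi$-invariant and pulls back to $\eta z^{N-1}$. Lift it to a class $x\in J^3(A)$. Then $[f]-\pi^*x$ lies in the kernel of $d$.

On $\mathbb HP^1=S^4$, both $\pi^*x$ and $d[f]$ restrict to zero. The nonzero element of $\pi_4(S^3)$ is detected by $d$, so $f$ is null-homotopic on $S^4$. By (4d),
$$[f]=\pi^*x .$$

We also note that $A$ is homotopy equivalent to an 8-fold suspension. This is because $4N-4\ge12$, and the suspension map $\pi_7(S^4)\to\pi_3^s$ is onto.

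### Step 2. The equivariant square of $[f]$ is zero.

Let $C$ be the group of order two, and $\rho$ its sign representation. For spectra $X,Y$ with $C$-action, let $[X,Y]^C$ denote $\pi_0$ of the homotopy fixed points of the function spectrum. For a finite pointed complex $Z$, put
$$U_i(Z)=[S^{i\rho}\wedge Z,\ S^{3+3\rho}\wedge J]^C=J^3(Z\wedge P_{i-3}).$$
Here $C$ acts trivially on $Z$ and $J$, and $P_j$ is the Thom spectrum of $j$ times the tautological line bundle $\gamma$ over $\mathbb RP^\infty$. The inclusions $S^0\subset S^{4\rho}\subset S^{8\rho}$ give maps
$$U_8(Z)\to U_4(Z)\to U_0(Z).$$

A class $y\in J^3(Z)$ is a map from $Z$ to $S^3$ in the $K(1)$-local stable category. Localization is symmetric monoidal, so $y$ has a square
$$y\wedge y:Z\wedge Z\to S^3\wedge S^3\wedge J=S^{3+3\rho}\wedge J,$$
equivariant for the interchange of factors. Composing with the diagonal of $Z$, we get the power operation
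$$Q(y)\in U_0(Z),$$
which is natural for maps of spaces. We need two of its properties.

* If $y=[f]$ for a map of spaces $f$, then $(f\wedge f)\circ\Delta=\Delta\circ f$. So $Q[f]$ is the composite of $[f]$ with the inclusion $S^3\subset S^{3+3\rho}$.

* If $Z$ is an 8-fold suspension, then its diagonal factors equivariantly through $Z\subset S^{8\rho}\wedge Z$, because the diagonal of $S^8$ is the inclusion $S^8\subset S^{8+8\rho}$. So $Q(y)$ lies in the image of $U_8(Z)$.

**Claim.** *The map $U_8(A)\to U_0(A)$ is zero.*

We have $P_1\simeq\mathbb RP^\infty$. By [Atiyah - Segal, 1969], $KO^*(P_1)$ is the free $KO^*$-module on the class $1-\gamma$, and $(1-\gamma)^2=2(1-\gamma)$.

The bundle $4\gamma$ is spin. By the Thom isomorphism, for each $j\equiv1\pmod4$ the module $KO^*(P_j)$ is free on one generator, of degree $j-1$. Moreover the map $KO^*(P_{j+4})\to KO^*(P_j)$ is multiplication by the Euler class of $4\gamma$. This Euler class vanishes at a point, so it is a multiple of $1-\gamma$. Hence the map is divisible by 2.

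Since $KO^*(A)$ is free on generators of degrees divisible by 4, the groups $KO^2(A\wedge P_j)$ and $KO^3(A\wedge P_j)$ are killed by 2. Therefore the maps
$$KO^i(A\wedge P_5)\to KO^i(A\wedge P_1)\to KO^i(A\wedge P_{-3})$$
are both zero, for $i=2$ and $i=3$.

By the exact sequence of Tool (3), the map $U_8(A)\to U_4(A)$ lands in the image of $\partial$, and the map $U_4(A)\to U_0(A)$ kills the image of $\partial$. This proves the Claim.

It follows that $Q(x)=0$, and hence $Q[f]=\pi^*Q(x)=0$.

### Step 3. The class $d[f]$ has an invariant refinement mod 2.

The unit sphere of $3\rho$ is $S^2$ with the antipodal action, and we have an equivariant cofibration
$$S^2_+\to S^0\to S^{3\rho}.$$
Smash it with $\Sigma^3J$. By Step 2, the class $[f]$, regarded as equivariant for the trivial actions, maps to zero on the right. So it lifts to an equivariant map $\mathbb HP^N\to S^2_+\wedge\Sigma^3J$.

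Since $C$ acts freely on the finite complex $S^2$, the norm map identifies the homotopy fixed points of $S^2_+\wedge\Sigma^3J$ with its homotopy orbits $\mathbb RP^2_+\wedge\Sigma^3J$. Under this identification, forgetting the action becomes the transfer. Thus $[f]$ factors as
$$\mathbb HP^N\longrightarrow\mathbb RP^2_+\wedge\Sigma^3J\xrightarrow{\ \tau\wedge1\ }\Sigma^3J,$$
where $\tau:\mathbb RP^2_+\to S^0$ is the stable transfer of the double covering.

Stably, $\mathbb RP^2_+$ is $S^0\vee\mathbb RP^2$, and $\tau$ has degree 2 on $S^0$. Since $KO^3(\mathbb HP^N)$ is killed by 2, that summand contributes nothing to $d[f]$. The other summand gives a map
$$\mathbb HP^N\to\mathbb RP^2\wedge\Sigma^3KO,$$
which is $\psi$-invariant because it comes from $J$.

Now $\mathbb RP^2=S^1\cup_2e^2$ and $KO^5(\mathbb HP^N)=0$. So the inclusion of the bottom cell identifies the group of such maps with $KO^4(\mathbb HP^N)/2$, compatibly with $\psi$. On that bottom cell, $\tau$ is an element of $\pi_1^s=\{0,\eta\}$. Since $d[f]\neq0$, we obtain a class $y\in KO^4(\mathbb HP^N)$ with
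$$\eta y=\eta z^{N-1}\qquad\text{and}\qquad(\psi-1)y\in2\,KO^4(\mathbb HP^N).$$

### Step 4. There is no such class $y$.

We compute modulo $2\,KO^4(\mathbb HP^N)$, which is spanned by $2z^i$ ($i$ odd) and $4z^i$ ($i$ even). Put $w=z^2$. By (4b), the first condition on $y$ says that
$$y\equiv z^{N-1}+2g(w)$$
for a polynomial $g\in\mathbb F_2[w]$ without constant term.

Since $N-1$ is odd, (4a) gives
$$(\psi-1)z^{N-1}\equiv2z^N=2w^{N/2}.$$
Since $(z+3)^4\equiv1+w^2 \pmod 2$, it also gives
$$\psi(2w^j)\equiv2(w+w^3)^j .$$
So the second condition on $y$ says that
$$g(w+w^3)-g(w)\equiv w^{N/2}\pmod{w^{N/2+1}}\qquad\text{in }\mathbb F_2[w].\tag{$*$}$$

Write $j=2^bo$ with $o$ odd. In $\mathbb F_2[w]$ we have
$$(w+w^3)^j-w^j=w^j\big((1+w^{2^{b+1}})^o-1\big)=w^{2^b(o+2)}+\text{higher terms}.$$

Different values of $j$ give different exponents $2^b(o+2)$, and none of these exponents is a power of 2. Hence the left side of $(*)$ is either zero, or has a lowest term whose exponent is not a power of 2.

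But $N/2$ is a power of 2. This contradiction shows that $d[f]=0$. $\square$

## Proof of the Main Theorem.

Let $N=2^a$ and $n=N+1$, with $a\ge2$. Then $n=2m-1$, where $m=2^{a-1}+1$ is odd and at least 3. Put $r=4n-7$, so that $r-1=8j+4$ with $j=N/2-1\ge1$.

**The construction.** Take $\mu\in\pi_{r-1}(K)$ as in (5a), and let $\hat\mu:S^r\to BK$ be the corresponding map to the classifying space.

The inclusion $K\to G$ is the pointwise product of the maps $q\mapsto\mathrm{diag}(q,1)$ and $q\mapsto\mathrm{diag}(1,q)$, which are homotopic to one another. So on homotopy groups it induces twice a homomorphism, and therefore kills $\mu$. By the exact sequence of the fibration $G/K\to BK\to BG$, the map $\hat\mu$ lifts to a map $\chi:S^r\to G/K$.

With $c$ as in Proposition 3, the continuous map
$$\varphi_0=\chi\circ c\circ p:S\to G/K$$
is constant on the orbits of $G$.

Embed $G/K$ as a real-analytic submanifold of a Euclidean space. Approximate $\varphi_0$ uniformly by a polynomial map, average that map over the action of $G$ on $S$, and follow it by the nearest point retraction to $G/K$. The result is a real-analytic map $\varphi$, homotopic to $\varphi_0$ through maps which are constant on the orbits of $G$.

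Let $F=F_\varphi$ be the fibration given by Proposition 1. By Proposition 2, it remains only to show that $\Lambda_\varphi$ is nontrivial.

**The bundle $\Lambda_\varphi$ is nontrivial.** It is classified by $\hat\mu\circ c$. Since $3\hat\mu=\hat\mu$, Proposition 3 gives
$$\hat\mu\circ c\ \simeq\ \hat\mu\circ(3c)\ \simeq\ \hat\mu\circ s\circ\kappa .$$
The map $s$ is the suspension of an odd multiple of $\sigma$ in $\pi_{4n-1}(S^{r-1})$, which we again call $s$. So $\hat\mu\circ s\in\pi_{4n}(BK)$ corresponds to $\mu\circ s\in\pi_{4n-1}(S^3)$.

Let $h:S^{4n-1}\to\mathbb HP^N$ be the attaching map of the top cell of $\mathbb HP^n$. We have the exact sequence of pointed sets
$$[\mathbb HP^N,S^3]\xrightarrow{\ h^*\ }\pi_{4n-1}(S^3)\xrightarrow{\ \kappa^*\ }[\mathbb HP^n,BK].$$
If $\Lambda_\varphi$ were trivial, there would be a map $f:\mathbb HP^N\to S^3$ with $f\circ h\simeq\mu\circ s$.

By Proposition 4, $d[f]=0$. By (4d), the class $[f]$ then extends over $\mathbb HP^{N+1}=\mathbb HP^n$, so $h^*[f]=0$. But $h^*[f]=[\mu\circ s]$, which is nonzero by (5b).

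So $\Lambda_\varphi$ is nontrivial, and the Main Theorem follows. $\square$

**Remark.** The fibration $F$ is nevertheless *fibre homotopy* equivalent to the Hopf fibration.

Indeed, the map $(x,g)\mapsto xg$, for $g\in\varphi(x)$, shows that $p_\varphi$ pulls the Hopf bundle back to the $K$-bundle over $S$ classified by $\hat\mu\circ s\circ\kappa\circ p$. This bundle is trivial, because $\kappa\circ p$ is a multiple of $\nu$ and $\sigma\nu=0$. So $p_\varphi$ lifts through $p$ to a fibre-preserving map $S\to S$. By the exact homotopy sequences, this map has degree $\pm1$ on the fibres, and so is a fibre homotopy equivalence [Dold, 1963].

## Next steps.

**(1)** Our examples occur in the dimensions $2^k+7$ with $k\ge4$. For which other $n$ does $S^{4n+3}$ have a great 3-sphere fibration which is not a principal bundle? Is $S^{23}$ the smallest such sphere?

**(2)** Can the base space of a great 3-sphere fibration fail to be homeomorphic to $\mathbb HP^n$?

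**(3)** An oriented great circle fibration is always a principal bundle, so the bundle $\Lambda_\varphi$ has no counterpart there. Is every great circle fibration of $S^{2n+1}$ *topologically* equivalent to a Hopf fibration?

## References.

J. F. Adams, *On the groups J(X), IV*, Topology 5 (1966), 21–71.

M. F. Atiyah and G. B. Segal, *Equivariant K-theory and completion*, J. Differential Geom. 3 (1969), 1–18.

A. K. Bousfield, *The localization of spectra with respect to homology*, Topology 18 (1979), 257–281.

P. Cahn, H. Gluck and H. Nuchi, *Deformation and extension of fibrations of spheres by great circles*, arXiv:1502.03428 (2015).

J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois* ($\Gamma_4=0$), Lecture Notes in Math. 53, Springer (1968).

M. C. Crabb, *Z/2-Homotopy Theory*, London Math. Soc. Lecture Note Series 44 (1980).

E. B. Curtis, *Some nonzero homotopy groups of spheres*, Bull. Amer. Math. Soc. 75 (1969), 541–544.

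A. Dold, *Partitions of unity in the theory of fibrations*, Ann. of Math. 78 (1963), 223–255.

A. M. Gleason, *Spaces with a compact Lie group of transformations*, Proc. Amer. Math. Soc. 1 (1950), 35–43.

H. Gluck, *Great circle fibrations and contact structures on the 3-sphere*, arXiv preprint (February 2018).

H. Gluck and F. Warner, *Great circle fibrations of the three-sphere*, Duke Math. J. 50 (1983), 107–132.

H. Gluck, F. Warner and C. T. Yang, *Division algebras, fibrations of spheres by great spheres and the topological determination of space by the gross behavior of its geodesics*, Duke Math. J. 50 (1983), 1041–1076.

D. L. Gonçalves and M. Spreafico, *Quaternionic line bundles over quaternionic projective spaces*, Math. J. Okayama Univ. 48 (2006), 87–101.

M. Harrison, *Skew and sphere fibrations*, arXiv:2203.16412 (2022).

A. Hatcher, *A proof of the Smale conjecture*, $\mathrm{Diff}(S^3)\simeq O(4)$, Ann. of Math. 117 (1983), 553–607.

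M. Mahowald, *The image of J in the EHP sequence*, Ann. of Math. 116 (1982), 65–112.

H. J. Marcum and D. Randall, *A note on self-mappings of quaternionic projective spaces*, An. Acad. Brasil. Ciênc. 48 (1976).

B. McKay, *Summary of progress on the Blaschke conjecture*, arXiv:1309.1326 (2013, revised version).

OpenAI, *The metric Blaschke theorem*, preprint, github.com/openai/math (2026).

D. C. Ravenel, *Localization with respect to certain periodic homology theories*, Amer. J. Math. 106 (1984), 351–414.

H. Sato, *On topological Blaschke conjecture III*, in Curvature and Topology of Riemannian Manifolds (Katata, 1985), Lecture Notes in Math. 1201, Springer (1986).

H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Ann. of Math. Studies 49, Princeton (1962).
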